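\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Kite}{\mathsf K}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}

\title{Weight and Rigidity of Renormalized Feynman Amplitudes}
\author{Claude}
\date{Autonomous unpublished manuscript}

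\begin{document}
\begin{abstract}
We show that the loop number controls the Hodge structure and the monodromy of a renormalized Feynman amplitude. At $L$ loops in even dimension $D$, for any number of legs, any masses and any numerator, every Hodge type $(p,q)$ of the amplitude satisfies $0\le p,q\le DL/2$, $p\le Lq$ and $q\le Lp$. This proves the conjectured bound $DL/2$ on the transcendental weight. With rigidity measured by the Hodge level, it also proves the bound $(L-1)D/2$ proposed by Bourjaily, McLeod, von Hippel and Wilhelm. Similar bounds hold for odd $D$. In four dimensions we show that rigidity $2L-2$ is attained at every loop order. The bounds pass to analytic continuations, discontinuities and kinematic limits.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Renormalized Feynman rules turn a graph $\Gamma$ into a multi-valued function $\Phi_R(\Gamma)$ of masses and momenta. At one loop in four dimensions one meets only logarithms and dilogarithms, however many legs are attached. Elliptic curves and K3 surfaces appear at two loops, and Calabi--Yau varieties of growing dimension appear after that. How complicated can the function be at a given loop order?

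Kreimer and Yeats \cite{KY} model the Hodge structure and monodromy of $\Phi_R(\Gamma)$ by triangular matrices of contracted and cut graphs, and show that this model is compatible with renormalization. The depth of these matrices grows with the number of vertices. Similarly, the parametric motive of Bloch, Esnault and Kreimer \cite{BEK} and of Brown \cite{Br1} lives on a variety whose dimension grows with the number of edges. Computations suggest that only the loop number $L=|\Gamma|$ and the space-time dimension $D$ should matter. Two conjectures express this.

The first says that the transcendental weight is at most $\lfloor DL/2\rfloor$, so at most $2L$ in four dimensions. Hannesdottir, McLeod, Schwartz and Vergu \cite{HMSV} derived this for polylogarithmic integrals with generic masses, from the expansion at non-degenerate Landau singularities.

The second concerns the \emph{rigidity}, the dimension of the non-polylogarithmic geometry in the integral. Bourjaily, McLeod, von Hippel and Wilhelm \cite{BMHW} bounded it by $2(L-1)$ for massless four-dimensional integrals with exactly $2L+2$ propagators. They conjectured the same bound for all four-dimensional integrals and asked whether $(L-1)D/2$ is a bound in every even dimension. Both conjectures guide current constructions of master integrals \cite{Bou}.

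Here we prove both, as statements about mixed Hodge structures. For even $D$ we show that every Hodge type $(p,q)$ of a convergent or renormalized $L$-loop integral lies in the kite
\[
0\le p,q\le DL/2,\qquad p\le Lq,\qquad q\le Lp .
\]
The far corner $(DL/2,DL/2)$ gives the weight bound. The side corner $(DL/2,D/2)$ gives the rigidity bound. We construct graphs which reach the side corner in four dimensions for every $L$. For graphs with $L\ge2$ in any even dimension we also obtain the bound $3L-4$, which is better than the proposed one when $D\ge6$.

The two kinds of inequality come from different representations. Momentum space has dimension $DL$, and a factor $\pi^{DL/2}$ splits off the integral. This gives $p\le DL/2$. In parametric space the singularities have degrees $L$ and $L+1$, and this gives $p\le Lq$. We combine the two by showing that both representations define the same motivic period.

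We should be precise about rigidity. In \cite{BMHW} it is described informally as the number of integrations which remain when all polylogarithmic ones are done. We measure it by the Hodge level $\max|p-q|$, which does not depend on an order of integration. Polylogarithms have level $0$, curves of positive genus have level $1$, and the middle cohomology of a Calabi--Yau $d$-fold has level $d$. We do not construct a $(2L-2)$-fold integral over polylogarithms. We also make no claim about Laurent coefficients of bare integrals in dimensional regularization.

The closest Hodge-theoretic results are at low loop order. The one-loop case is due to Bloch and Kreimer \cite{BK} and, in momentum space, to Mounoud \cite{Mo}. Doran, Harder and Vanhove \cite{DHV} treat planar two-loop graphs and the two-loop K3 surface. The passage from quadrics to graph polynomials is studied in \cite{BEK}, and a momentum space motive in \cite{MT}. The low degree of graph polynomials is exploited arithmetically in \cite{BS} and geometrically in \cite{Schi}. Our main outside input is the theorem of Esnault, Nori and Srinivas \cite{ENS} on varieties of low degree.

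\subsection*{Organization of the paper}
Section~\ref{sec types} defines the integrals and their Hodge types and states the main theorem. The formal construction behind it is in Appendix~\ref{app mot}. Section~\ref{sec proof} proves the theorem. Section~\ref{sec mono} applies it to renormalized amplitudes and their monodromy. Section~\ref{sec sharp} shows that the rigidity bound is sharp in four dimensions, using a volume estimate proved in Appendix~\ref{app vol}. Section~\ref{sec concl} concludes.

\section{Feynman integrals and their Hodge types}\label{sec types}

\subsection{Integrals}
Fix integers $D,L\ge1$. Put $n=DL$ and $h=\lfloor n/2\rfloor$, and let $\varepsilon\in\{0,1\}$ be the parity of $D$. The loop momenta are $k=(k_1,\dots,k_L)\in(\R^D)^L$, with the Euclidean metric. A \emph{propagator} is a polynomial
\[
Q_e(k)=\Big(\sum_{i=1}^L\ell_{e,i}k_i+p_e\Big)^2+m_e^2,\qquad \ell_e\in\R^L\setminus\{0\},\quad p_e\in\R^D,\quad m_e^2\ge0 .
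\]
\begin{defn}\label{def int}
An \emph{$L$-loop integral} is an absolutely convergent integral
\[
I=\frac1{\pi^{n-h}}\int_{\R^n}\frac{P(k)\,d^nk}{Q_1(k)\cdots Q_N(k)},
\]
where $P$ is a real polynomial and the $Q_e$ are propagators, not necessarily distinct.
\end{defn}
Masses may vanish and momenta may be exceptional. The $\ell_e$ need not come from a graph, which will allow us to include counterterms. We fix a real closed field $\Bbbk\subset\R$ containing all the data. For algebraic kinematics one can take the real algebraic numbers.

\subsection{Motivic periods}
We work with Nori motives over $\Bbbk$ \cite{HM} and follow \cite{Br2}. The basic motives are relative cohomology groups $H^d(X,B)$. Every motive has a Betti and a de Rham realization and carries a mixed Hodge structure. Its \emph{types} are the pairs $(p,q)$ with $\gr_F^p\gr^W_{p+q}\ne0$. The set of types is symmetric in $p$ and $q$.

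A \emph{framed motive} is a triple $(M,\omega,\sigma)$ with $\omega\in M_{dR}$ and $\sigma\in M_B^\vee$. A morphism of framed motives is a morphism $\varphi$ of motives with $\varphi(\omega)=\omega'$ and $\sigma=\sigma'\circ\varphi$. A \emph{motivic period} $[M,\omega,\sigma]$ is a class for the equivalence relation generated by such morphisms. Motivic periods form a $\Bbbk$-algebra under $\oplus$ and $\otimes$, and each has a numerical value $\langle\sigma,\omega\rangle$.

Let $M'\subset M$ be the smallest submotive with $\omega\in M'_{dR}$, and let $M''\subset M'$ be the largest submotive killed by $\sigma$. We call $M'/M''$ the \emph{minimal motive}. A morphism of framed motives $M_1\to M_2$ maps $M_1'$ onto $M_2'$, and the preimage of $M_2''$ in $M_1'$ is $M_1''$. So the minimal motive depends only on the motivic period. We define the \emph{types of a motivic period} to be those of its minimal motive. They occur in every motive which represents the period, so restrictions obtained from different representations hold simultaneously.

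The following proposition is proved in Appendix~\ref{app mot}. All semi-algebraic objects are defined over $\Bbbk$, and functions on subsets of $\R^d$ are extended by zero.

\begin{prop}\label{prop mot}
Every integrable semi-algebraic function $f$ on $\R^d$ has a motivic period $\int^\mm f$, of value $\int f$, with the following properties.
\begin{enumerate}
\item It equals $[H^d(X,B),\omega,\sigma]$ for every model of $f$ in the sense of Definition~\ref{def model}. Its types lie in $[0,d]^2$.
\item It is $\Bbbk$-linear in $f$ and invariant under semi-algebraic changes of variables.
\item $\int^\mm f(x)g(y)=\int^\mm f\cdot\int^\mm g$.
\end{enumerate}
\end{prop}
Informally, a model writes the integral as that of a regular form $\omega$ on a smooth $d$-fold $X$, over a relatively compact domain $\sigma$ with boundary in $B$.

We need two elementary cases. Let $\Delta=\{x\in\R_{>0}^N:\sum x_e=1\}$, with measure $dx_1\cdots dx_{N-1}$. Affine space relative to the faces of $\Delta$ has cohomology $\Q(0)$, so $\int_\Delta^\mm1=1/(N-1)!$.

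\begin{lem}\label{lem pi}
There is a period $\varpi_n$ of a rank one motive of type $(n-h,n-h)$, with value $\pi^{n-h}$, such that
\[
\int^\mm_{\R^n}\frac{u^\alpha}{(1+u^2)^N}=c_{\alpha}\varpi_n,\qquad c_\alpha\in\Bbbk,
\]
whenever $|\alpha|+n<2N$.
\end{lem}
\begin{proof}
Let $X_n=\PP^n\setminus\{u_0^2+u^2=0\}$. The pair $(X_n,X_{n-1})$, with $X_{n-1}=\{u_0=0\}$ and $\sigma=\R^n$, gives a model for all these integrals. The space $X_j$ retracts onto $\PP^j(\R)$. Its reduced rational cohomology is zero for even $j$. For odd $j$ it has rank one and lies in degree $j$, and the residue along the quadric shows that its type is $(\frac{j+1}2,\frac{j+1}2)$. Hence $H^n(X_n,X_{n-1})$ has rank one and type $(n-h,n-h)$. Finally $\int(1+u^2)^{-n}d^nu=\pi^{n/2}\Gamma(n/2)/\Gamma(n)$ is a non-zero rational multiple of $\pi^{n-h}$.
\end{proof}
The period $\varpi_n$ is invertible, and multiplication by it shifts types by $(n-h,n-h)$.

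\subsection{The main theorem}
\begin{defn}
The motivic lift of an $L$-loop integral is $I^\mm=\varpi_n^{-1}\int^\mm P/(Q_1\cdots Q_N)$. The \emph{weight} of $I$ is the maximum of $(p+q)/2$ over the types of $I^\mm$. The \emph{rigidity} of $I$ is the maximum of $|p-q|$.
\end{defn}
With this normalization $\pi$ and $\log2$ have weight one, as in the physics literature.

\begin{thm}\label{thm main}
The types of every $L$-loop integral in dimension $D$ lie in
\[
\Kite_{D,L}=\big\{(p,q):\ 0\le p,q\le h,\ \ p+\varepsilon\le L(q+\varepsilon),\ \ q+\varepsilon\le L(p+\varepsilon)\big\}.
\]
In particular the weight is at most $\lfloor DL/2\rfloor$, and the rigidity is at most
\[
\rho_{D,L}=\lfloor DL/2\rfloor-\lfloor D/2\rfloor .
\]
\end{thm}

\begin{ex}
At one loop only types $(p,p)$ are allowed. For $D=4$ and $L=2$ the allowed types with $p>q$ are $(2,1)$, $(3,2)$, $(4,3)$ and $(4,2)$.

The cohomology of the complement of the Symanzik hypersurface can have other types. For the pentabox, this hypersurface in $\PP^7$ carries a piece $H^1(E)(-2)$ with $E$ elliptic, which the Picard--Fuchs operator was observed not to detect \cite{DHV}. In the complement this piece has types $(5,4)$ and $(4,5)$. Theorem~\ref{thm main} therefore excludes it from the minimal motive.
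\end{ex}

\section{Momentum space and parametric space}\label{sec proof}

\subsection{The Feynman trick}
We may assume $P\ne0$. Convergence then forces the $\ell_e$ to span $\R^L$. For $x\in\R^N_{>0}$ write
\[
Q_x=\sum_ex_eQ_e=\sum_{i,j}A_{ij}\,k_i\cdot k_j+2\sum_ib_i\cdot k_i+c .
\]
Here $A,b,c$ are linear in $x$, and $A$ is positive definite. The Symanzik polynomials
\[
\cU=\det A,\qquad \cF=\cU\,(c-b^TA^{-1}b)=\cU\min_kQ_x
\]
are homogeneous of degrees $L$ and $L+1$. With $v_e^\mu=(\ell_e,p_e^\mu)\in\R^{L+1}$, the Schur complement formula gives
\[
\cF=\cU\sum_em_e^2x_e+\sum_{\mu=1}^D\det\Big(\sum_ex_e\,v_e^\mu(v_e^\mu)^T\Big).
\]
By the Cauchy--Binet formula, $\cU$ and $\cF$ have non-negative coefficients. Also $\cF\neq0$. Otherwise all $Q_e$ would be homogeneous about a common zero, and the integral would diverge along almost every ray from that point.

\begin{prop}\label{prop trick}
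We have $I^\mm=\int^\mm_\Delta f$, where $f$ is homogeneous of degree $-N$ and of the form
\[
f=\cU^{-D/2}\,(\cF/\cU)^{n/2-N}\,\tilde P/\cU^a,\qquad \tilde P\in\Bbbk[x],\quad a\in\Z_{\ge0}.
\]
\end{prop}
\begin{proof}
For almost all $k$ the map $y_e=x_eQ_e/Q_x$ is a diffeomorphism of $\Delta$ with Jacobian $Q_1\cdots Q_N/Q_x^N$. Hence $P/Q_x^N$ is integrable on $\Delta\times\R^n$, and Proposition~\ref{prop mot} gives
\[
\varpi_nI^\mm=(N-1)!\int^\mm_{\Delta\times\R^n}\frac{P}{Q_1\cdots Q_N}=(N-1)!\int^\mm_{\Delta\times\R^n}\frac P{Q_x^N}.
\]
Now substitute $k=-A^{-1}b+(\cF/\cU)^{1/2}A^{-1/2}u$, which is semi-algebraic. The last integrand, including the factorial, becomes
\[
\sum_\alpha f_\alpha(x)\frac{u^\alpha}{(1+u^2)^N},\qquad\text{where}\quad\sum_\alpha f_\alpha u^\alpha=(N-1)!\,\cU^{-D/2}(\cF/\cU)^{n/2-N}P(k).
\]
By Fubini's theorem only terms with $|\alpha|+n<2N$ occur. On the space of such polynomials in $u$, the $L^1$ norm with weight $(1+u^2)^{-N}$ bounds every coefficient up to a constant. So each $f_\alpha$ is integrable on $\Delta$. Proposition~\ref{prop mot} and Lemma~\ref{lem pi} now give $I^\mm=\int_\Delta^\mm f$ with $f=\sum c_\alpha f_\alpha$.

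Numerically $f(x)=(N-1)!\,\pi^{h-n}\int PQ_x^{-N}d^nk$, which is homogeneous of degree $-N$. The $c_\alpha$ are moments of a rotation invariant measure, so in each degree they form a multiple of a symmetrized product of Kronecker deltas. The average of $P(k)$ is therefore a polynomial in the entries of $A^{-1}b$ and $(\cF/\cU)A^{-1}$. This gives the stated form.
\end{proof}

\begin{rem}
For a convergent scalar graph with generic Euclidean kinematics and even $D$, the blow-up constructed in \cite{Br1} is a model of $f$. In that case $I^\mm$ is Brown's motivic amplitude, up to a rational factor.
\end{rem}

\subsection{Complements of hypersurfaces of low degree}
The following theorem was proved for one equation in \cite{DD} and in general in \cite{ENS}. It assumes nothing about singularities.

\begin{thm}[Deligne--Dimca, Esnault--Nori--Srinivas]\label{thm ENS}
Let $S\subset\PP^m$ be defined by equations of degrees $d_1\ge\dots\ge d_r$, and put $\kappa=\lfloor(m-d_2-\dots-d_r)/d_1\rfloor$. Then $F^\kappa H^i_c(\PP^m\setminus S)=H^i_c(\PP^m\setminus S)$ for all $i$.
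\end{thm}
By Poincar\'e duality, the types of $H^*(\PP^m\setminus S)$ then satisfy $p\le m-\kappa$. Put
\[
\mathsf W_L=\{(p,q):\ p,q\ge0,\ p\le Lq,\ q\le Lp\}.
\]
This set is stable under adding $(1,1)$.

\begin{lem}\label{lem wedge}
Let $\cU$ and $\cF$ be any homogeneous polynomials of degrees $L$ and $L+1$ on $\PP^m$, and let $T\subset\PP^m$ be the coordinate torus. The cohomology of $\PP^m\setminus\{\cU\cF=0\}$ and that of $T\setminus\{\cU\cF=0\}$ have types in $\mathsf W_L$.
\end{lem}
\begin{proof}
The variety $Y=\PP^m\setminus\{\cU\cF=0\}$ is affine, so $H^j(Y)=0$ for $j>m$. For $j<m$, restriction to a general $\PP^j$ is injective on $H^j(Y)$ by the Zariski--Lefschetz theorem \cite{HL}. So it is enough to treat $H^m(Y)$.

Let $Y_1$, $Y_2$ and $Y'$ be the complements of $\{\cU=0\}$, $\{\cF=0\}$ and $\{\cU=\cF=0\}$. The Mayer--Vietoris sequence contains
\[
H^m(Y_1)\oplus H^m(Y_2)\to H^m(Y)\to H^{m+1}(Y').
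\]
In Theorem~\ref{thm ENS} we have $\kappa\ge(m-L)/(L+1)$ for $Y_1$ and $Y_2$, and $\kappa\ge(m-2L)/(L+1)$ for $Y'$. Thus each of the three outer groups, of degree $i$ say, satisfies
\[
p\le\frac L{L+1}\,(i+1).
\]
For an open subset of $\PP^m$, the group $H^i$ has weights at least $i$, and its part of weight $i$ is the image of $H^i(\PP^m)$ \cite[II, 3.2.17]{De}. A type with $p\ne q$ therefore has $p+q\ge i+1$. It follows that $(L+1)p\le L(p+q)$, that is $p\le Lq$. The other inequality follows by symmetry, and types $(p,p)$ with $p\geq0$ lie in $\mathsf W_L$ anyway.

For the torus, remove the coordinate hyperplanes $H$ one at a time. For $Y''$ open in $\PP^m$ the Gysin sequence contains
\[
H^j(Y'')\to H^j(Y''\setminus H)\to H^{j-1}(Y''\cap H)(-1).
\]
The claim follows by induction on the number of hyperplanes removed.
\end{proof}

\subsection{Toric models}
For $w\in\Z^N$ and a polynomial $G$, let $G_w$ be the coefficient of the lowest power of $t$ in $G(t^{w_1}x_1,\dots,t^{w_N}x_N)$. Let $T$ be the torus of $\PP^{N-1}$.

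\begin{prop}\label{prop toric}
Let $G\ne0$ be homogeneous with non-negative coefficients. Let $f\in\Bbbk[x,1/G]$ be homogeneous of degree $-N$ and integrable on $\Delta$. Let $\mathsf W\subset\Z^2$ be stable under adding $(1,1)$. If the cohomology of $T\setminus\{G_w=0\}$ has types in $\mathsf W$ for all $w$, then so does $\int^\mm_\Delta f$.
\end{prop}
\begin{proof}
By homogeneity, $f\,dx$ is the restriction to $\Delta$ of a regular top form $\omega$ on $T\setminus\{G=0\}$. Choose a smooth projective toric variety $\bar X\supset T$ whose fan refines the normal fan of the Newton polytope of $G$. Let $Z$ be the closure of $\{G=0\}\cap T$, put $X=\bar X\setminus Z$, and let $B\subset X$ be the toric boundary.

Consider the chart of a maximal cone, with coordinates $t_i$. There the closure of $\Delta$ is $\R_{\ge0}^{N-1}$, and $G$ is a monomial times a polynomial $g$ with non-negative coefficients and $g(0)>0$. So the closure of $\Delta$ misses $Z$. The form $\omega$ is a Laurent polynomial times $g^{-a}dt$. A negative power of some $t_i$ would make the integral diverge near a general point of the face $t_i=0$. Hence $\omega$ is regular on $X$, and $(X,B,\Delta,\omega)$ is a model.

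Let $O$ be a torus orbit and let $w$ lie in the relative interior of its cone. Then $T\setminus\{G_w=0\}$ is the product of $O\setminus Z$ with a torus. So $H^*(O\setminus Z)$ has types in $\mathsf W$. The variety $X$ and all intersections of components of $B$ are smooth and are stratified by the sets $O\setminus Z$. By the Gysin sequences their cohomology has types in $\mathsf W$. These groups form the first page of the spectral sequence which computes $H^*(X,B)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm main}}
The period $\varpi_nI^\mm$ is a motivic integral over $\R^n$, so its types lie in $[0,n]^2$. Hence the types of $I^\mm$ satisfy $p,q\le h$. By Proposition~\ref{prop trick} they also satisfy $p,q\ge0$.

Let $D$ be even. Then $f$ lies in $\Bbbk[x,1/(\cU\cF)]$. We have $(\cU\cF)_w=\cU_w\cF_w$, and the factors have degrees $L$ and $L+1$. By Lemma~\ref{lem wedge} and Proposition~\ref{prop toric}, the types of $I^\mm$ lie in $\mathsf W_L$.

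Let $D$ be odd. One of $\cU,\cF$ has even degree $2d$. Call it $G$ and call the other $G'$. Proposition~\ref{prop trick} shows that $f=f_0\,G^{-a-1/2}$ with $f_0\in\Bbbk[x,1/G']$ and $a\in\Z_{\geq0}$. The substitution $t=y^dG^{-1/2}$ gives
\[
I^\mm\cdot\int^\mm_{t>0}\frac1{(1+t^2)^{a+1}}=\int^\mm_{\Delta\times\R_{>0}}\frac{d\cdot f_0\,y^{d-1}}{(G+y^{2d})^{a+1}}.
\]
The second factor on the left is a non-zero multiple of $\varpi_1$, which has type $(1,1)$. The right side is a projective integral over the positive orthant in the variables $(x,y)$. Its denominators $G+y^{2d}$ and $G'$ have non-negative coefficients, and their degrees are $L$ and $L+1$ in some order. As before its types lie in $\mathsf W_L$. So $(p+1,q+1)\in\mathsf W_L$ for every type $(p,q)$ of $I^\mm$.

Finally, on $\Kite_{D,L}$ we have
\[
p-q\le(p+\varepsilon)(1-1/L)\le(h+\varepsilon)(1-1/L).
\]
For even $D$ the right side is $(L-1)D/2$. For odd $D$ it is less than $h+1-D/2$, so $p-q\le h-(D-1)/2$. \qed

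\subsection{A bound independent of the dimension}
Chains of edges give quadric fibrations, as was used in \cite{DHV}. Applying this idea to all chains at once gives a second bound.

\begin{prop}\label{prop chain}
Let $D$ be even, and suppose that the $\ell_e$ span $\nu$ distinct lines. Then $I$ has rigidity at most $\nu-1$. In particular, a convergent integral of a connected bridgeless graph with $L\ge2$ loops has rigidity at most $3L-4$.
\end{prop}
\begin{proof}
Rescale the propagators so that parallel $\ell_e$ are equal. Then $A$ depends only on the $\nu$ sums $X_j$ of the variables in each class. Along the fibres of $(X_1,\dots,X_\nu)$ the polynomial $\cU$ is constant and $\cF$ has degree at most two. These conditions say that certain derivatives vanish. They pass to $\cU_w$ and $\cF_w$ with respect to the forms $(X_j)_w$, which are still linearly independent.

These forms therefore define a morphism $\phi:Y=T\setminus\{\cU_w\cF_w=0\}\to\PP^{\nu-1}$. Each non-empty fibre is an affine space with some hyperplanes and at most one quadric removed. Its compactly supported cohomology has only types $(a,a)$. By \cite{Sa}, the base has a stratification on whose strata $S$ the sheaves $R^i\phi_!\Q$ are admissible variations, and the Leray spectral sequence respects mixed Hodge structures. The graded pieces of these variations are polarizable, integral and of type $(a,a)$, so they become constant on a finite \'etale cover $S'$ of $S$.

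Every type of $H_c^*(Y)$ is thus a diagonal shift of a type of some $H_c^*(S')$, and has $|p-q|\le\nu-1$. By duality the same holds for $H^*(Y)$, and Proposition~\ref{prop toric} applies. For a graph, suppressing the two-valent vertices leaves at most $3L-3$ edges, so $\nu\le3L-3$.
\end{proof}

\section{Renormalization and monodromy}\label{sec mono}

\subsection{Renormalized amplitudes}
Let $\Gamma$ be a connected bridgeless graph with positive masses and a polynomial numerator. Zimmermann's renormalized integrand is a signed sum over forests of divergent subgraphs. In each term the integrands of the subgraphs in the forest are replaced by Taylor polynomials in their external momenta. Each term is again a polynomial divided by propagators, with new $\ell_e$ and $p_e$ and with the same $L$ loop momenta. For Euclidean momenta the sum is absolutely integrable \cite{Zi}. Over a common denominator it is an $L$-loop integral, and we obtain the following.

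\begin{cor}\label{cor ren}
The renormalized amplitude $\Phi_R(\Gamma)$ has types in $\Kite_{D,|\Gamma|}$.
\end{cor}
The same argument applies to any subtraction of the integrand at Euclidean points which gives an absolutely convergent integral, such as Lowenstein's for massless edges \cite{Lo}.

\begin{rem}
For even $D$ we have $\Kite_{D,L}+\Kite_{D,L'}\subset\Kite_{D,L+L'}$. The core Hopf algebra and its quotients in \cite{KY} are graded by the loop number. Hence the characters which send each $\Gamma$ to a motivic period with types in $\Kite_{D,|\Gamma|}$ form a group under convolution.
\end{rem}

\subsection{Amplitudes as functions}
We now let the kinematics vary. A \emph{variation} means an admissible graded-polarizable variation of rational mixed Hodge structure on a smooth connected complex variety $S$ \cite{SZ,Ka,Sa}. Variations form an abelian category. The relative cohomology of an algebraic family of pairs is a variation over a dense open subset of the base.

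\begin{defn}
A germ of an analytic function is \emph{of class $(D,L)$} if it equals $\langle\sigma,\omega\rangle$, where $\VV$ is a variation with types in $\Kite_{D,L}$, $\omega$ is an algebraic section of its vector bundle, and $\sigma$ is a local flat section of $\VV^\vee_{\mathbb C}$. We allow $S$ to be replaced by any variety \'etale over it.
\end{defn}
This class is closed under complex linear combinations, derivatives, algebraic substitutions and analytic continuation. In particular it is closed under taking discontinuities.

\begin{prop}\label{prop family}
Let $I(s)$ be a family of $L$-loop integrals whose data depend rationally on $s$ in an open set $\Omega\subset\R^r$. The germ of $I$ at each point of a dense subset of $\Omega$ is of class $(D,L)$.
\end{prop}
\begin{proof}
Let $\Bbbk_0$ be the real closure of the field generated by the coefficients of the family. Take $s_0\in\Omega$ with coordinates algebraically independent over $\Bbbk_0$, and let $\Bbbk$ be the real closure of $\Bbbk_0(s_0)$.

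The proof of Theorem~\ref{thm main} for $I(s_0)$, including Appendix~\ref{app mot}, links finitely many models by maps of pairs, direct sums and K\"unneth isomorphisms. All of these are defined over the function field of a variety $S$ which is \'etale over $\A^r_{\Bbbk_0}$ and has a real point above $s_0$. After shrinking $S$, the cohomology groups become variations, the maps become morphisms, and the forms become algebraic sections. Identities between these sections hold on $S$, because they hold at its generic point.

A semi-algebraic condition over $\Bbbk_0$ which holds at $s_0$ holds near $s_0$. So the models remain models for nearby $s$. By Hardt's triviality theorem \cite[Section 9.3]{BCR}, their domains give flat sections there. We thus obtain the same chain of morphisms between framed variations. Their common minimal subquotient represents $I(s)$, and its types obey every bound used in the proof of Theorem~\ref{thm main}.
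\end{proof}

\subsection{Limits}
On-shell, massless, threshold and high-energy limits usually lie outside $S$. After blowing up, such a limit is an approach to a divisor $E=\{t=0\}$ in a smooth variety containing $S$ as a dense open set. Let $(t,s')$ be algebraic local coordinates at a general point of $E$.

\begin{prop}\label{prop limit}
Let $f$ be of class $(D,L)$. After $t$ is replaced by a root, every branch of $f$ has a convergent expansion
\[
f=\sum_{a\ge a_0}\sum_{j=0}^hf_{a,j}(s')\,t^a\log^jt,
\]
and every $f_{a,j}$ is again of class $(D,L)$.
\end{prop}
\begin{proof}
We use the following facts \cite{Schm,SZ,Sa}. After taking a root of $t$, the monodromy around $E$ is unipotent, with logarithm $\mathsf N$. Over a dense open subset of $E$, Deligne's canonical extension restricts to the bundle of a variation $\psi\VV$, on which $\mathsf N$ has type $(-1,-1)$. The functor $\psi$ is exact and preserves the ranks of the $\gr_F^p$.

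Let $p_0$ and $p_1$ be the least and greatest Hodge indices of $\gr^W_w\VV$. Then $(p_1,p_0)$ is a type of $\VV$, so it lies in $\Kite_{D,L}$. The defining inequalities show that the whole square $[p_0,p_1]^2$ lies in $\Kite_{D,L}$. The types of $\psi\gr_w^W\VV$ lie in this square. Hence $\psi\VV$ has types in $\Kite_{D,L}$, and $\mathsf N^{h+1}=0$.

Multiply $\omega$ by a power of $t$ so that it lies in the canonical extension. Write $\sigma=\exp(\mathsf N\log t/2\pi i)\tilde\sigma$, where $\tilde\sigma$ is holomorphic at $t=0$. This gives the expansion with $a_0=0$. The coefficient $f_{0,j}$ is a constant multiple of $\langle\mathsf N^j\tilde\sigma,\omega\rangle|_E$, which is a period of $\psi\VV$.

For $a>0$ choose a polynomial $g(\theta)$ which is $0$ modulo $(\theta-a')^{h+1}$ for $0\le a'<a$, and $1$ modulo $(\theta-a)^{h+1}$. All periods of the section $t^{-a}g(\nabla_{t\partial_t})\omega$ grow at most logarithmically, so it lies in the canonical extension. Its pairing with $\sigma$ has the $f_{a,j}$ as its coefficients of order zero, and the previous case applies.
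\end{proof}

\subsection{Monodromy}
The next statement concerns the functions themselves and involves no choice of lift. Let $\mathcal B(f)$ be the span of the branches of $f$, viewed as a representation of $\pi_1(S)$. A \emph{meridian} is any conjugate of a small loop around a boundary divisor of a smooth compactification of $S$.

\begin{thm}\label{thm mono}
Let $f$ be obtained from a convergent or renormalized $L$-loop amplitude in dimension $D$, as in Proposition~\ref{prop family}, by analytic continuation, discontinuities, algebraic substitutions and limits. More generally, let $f$ be of class $(D,L)$.
\begin{enumerate}
\item On every sheet, the expansion of $f$ at any divisor contains at most $\lfloor DL/2\rfloor$ powers of the logarithm.
\item Every irreducible constituent of $\mathcal B(f)$ is a summand of a complexified polarizable variation of pure Hodge structure of level at most $\rho_{D,L}$. Meridians act on it with Jordan blocks of size at most $\rho_{D,L}+1$.
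\item If $\mathcal B(f)$ is unipotent, then $(\gamma_0-1)\cdots(\gamma_h-1)f=0$ for all meridians $\gamma_0,\dots,\gamma_h$. In particular, if $f$ is polylogarithmic, its symbol has length at most $\lfloor DL/2\rfloor$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is Proposition~\ref{prop limit}. The representation $\mathcal B(f)$ is a subquotient of $\VV^\vee_{\mathbb C}$, and the graded pieces of $\VV^\vee$ are semisimple local systems. This gives the first claim of (2). The second holds because $\mathsf N^{p_1-p_0+1}=0$ on each graded piece, in the notation of the previous proof.

For (3), give $\mathcal B(f)$ the filtration induced by $W$. Its weights lie in $[-2h,0]$. So it is enough to show that a meridian $\gamma$ acts trivially on every unipotent subquotient $V_1/V_0$ of $W_w\VV_{\mathbb C}^\vee/W_{w-2}\VV_{\mathbb C}^\vee$.

By the theorem of the fixed part, each graded piece splits as a sum of variations $G_j^0\oplus G'_j$, where $G_j^0$ is constant and $G_j'$ has no trivial constituent. Consider the subquotient variation with graded pieces $G^0_w$ and $G^0_{w-1}$. On it $\gamma-1$ vanishes on the graded pieces. By admissibility it then lowers weights by two, so it is zero.

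Now take $v\in V_1$. Since $V_1/V_0$ is unipotent, we can change $v$ by an element of $V_0$ so that its image in $G'_w$ is zero. Then $(\gamma-1)v$ lies in $G'_{w-1}\cap V_1$. This space has no trivial constituent, so it is contained in $V_0$. This proves the first claim of (3).

Finally, suppose that $f$ is a combination of iterated integrals of forms $d\log g$, with algebraic $g$ and algebraic coefficients. Replace $S$ by an \'etale cover of an open subset so that the $g$ are units and the coefficients are regular. Then $\mathcal B(f)$ is unipotent. If the symbol has length $m$, then $(\gamma_1-1)\cdots(\gamma_m-1)f$ is obtained by integrating its $m$ entries over the loops. A non-zero combination of forms $d\log g$ has a non-zero residue along some boundary divisor. So the result is non-zero for some meridians, and $m\le h$.
\end{proof}

For example, in four dimensions and one variable, an irreducible factor of the minimal differential operator of $f$ has order at most $2L-1$ if it has a point of maximally unipotent monodromy.

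\begin{rem}
A finite change of counterterms adds to $\Phi_R(\Gamma)$ a polynomial and constant multiples of renormalized amplitudes with fewer loops. Since $\Kite_{D,L}$ increases with $L$, Theorem~\ref{thm mono} holds for the dependence on the momenta in every scheme related to Zimmermann's in this way.
\end{rem}

\section{Maximal rigidity in four dimensions}\label{sec sharp}
The weight $2L$ is attained by the ladder integrals \cite{UD}. Families expected to have rigidity $2L-2$ were proposed in \cite{BMHW}, where a criterion from direct integration was checked through eleven loops. At two loops the K3 surface is established in \cite{DHV}. We now treat all loop orders.

Let $\Gamma_L$ have vertices $1,\dots,V$, where $V=L+3$, and all edges of the form $\{i,i+1\}$ and $\{i,i+3\}$. It has $L$ loops and $N=2L+2$ edges. Attach a leg to every vertex and give every edge its own mass. Then $\Gamma_1$ is the box and $\Gamma_2$ is the two-loop tardigrade.

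\begin{thm}\label{thm sharp}
For Euclidean momenta and positive masses outside a proper algebraic subset, the four-dimensional scalar integral of $\Gamma_L$ converges and has the type $(2L,2)$. Hence the maximal rigidity of $L$-loop integrals in four dimensions is exactly $2L-2$.
\end{thm}

The point is to show that the integrand has no pole at infinity on any compactification. We detect such poles by $p$-adic volumes, a method used for rational singularities by Aizenbud and Avni \cite{AA}. Orient the edges, and regard the edge momenta $k_e$ as coordinates on $\A^{4N}$. The external momenta are the net flows at the vertices. Put $z_e=k_e^2$.

\begin{prop}\label{prop vol}
Let $\KK$ be a $p$-adic field of odd residue characteristic. The function $\prod_e\max(1,|z_e|)^{-1}$ is integrable over the set of $(k_e)\in\KK^{4N}$ whose external momenta are integral.
\end{prop}
This is proved in Appendix~\ref{app vol}.

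\begin{proof}[Proof of Theorem~\ref{thm sharp}]
A spanning tree identifies $\A^{4N}$, over $\Z$, with the product of the space of external momenta and the space $\A^n$ of loop momenta, where $n=4L$. Work over the field of rational functions of the external momenta. Choose a smooth projective compactification $\bar X$ of $\A^n$, with strict normal crossing boundary $B$, on which each $z_e$ is a morphism to $\PP^1$. The divisor
\[
R=\operatorname{div}(d^nk)+\sum_ez_e^*(\infty)
\]
is supported on $B$. We claim that it is effective.

Suppose that a component of $B$ has multiplicity $a\le-1$ in $R$. Spread the construction out over a dense open subscheme of $\A^{4(V-1)}_{\Z[1/2]}$, keeping $\bar X$ smooth and $B$ a relative normal crossing divisor. Choose a closed point which lies on this component and on no other. Let $\KK$ be the unramified $p$-adic field with the same residue field.

On the residue disc of this point we have as coordinates the external momenta, which are integral, and $t_1,\dots,t_n$, where $t_1=0$ defines the component. On this disc
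\[
|d^nk|\prod_e\max(1,|z_e|)^{-1}=|t_1|^a\,|d^nt| .
\]
This is not integrable, contrary to Proposition~\ref{prop vol}. So $R$ is effective.

Now take general real external momenta and general positive masses. Put $A_e=z_e^*(-m_e^2)$ and $A=\sum A_e$. By generic smoothness each $A_e$ is smooth and $A+B$ has strict normal crossings. Since $\R^n$ is dense in $\bar X(\R)$, each $z_e$ maps $\bar X(\R)$ into $[0,\infty]$. Thus $A$ has no real points.

The form $\omega=d^nk/\prod(z_e+m_e^2)$ has divisor $R-A$. Hence the integral converges, and it has a model with cohomology
\[
M=H^n(\bar X\setminus A,\,B\setminus A).
\]
The complex $\Omega^\bullet_{\bar X}(\log(A+B))(-B)$ computes $M$ with its Hodge filtration. The form $\omega$ is a section of its top term, so $\omega\in F^nM$. At most $N$ components of $A$ pass through any point, so the weights of $M$ are at most $n+N$.

The integral is positive, so $\omega$ is non-zero in the minimal motive. That motive therefore has a type with $p\ge n$ and $p+q\le n+N$. After division by $\varpi_n$ we have a type of $I^\mm$ with $p\ge2L$ and $p+q\le2L+2$. The only such point of $\Kite_{4,L}$ is $(2L,2)$.
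\end{proof}

\begin{rem}
Since the weight $n+N$ occurs in $M$, the compactified maximal cut $\bigcap_eA_e$ is non-empty. It is smooth of dimension $2L-2$, and the residue of $\omega$ is a non-zero holomorphic top form on it.
\end{rem}

\section{Conclusions}\label{sec concl}
\subsection{Weight and rigidity}
In four dimensions the maximal weight at $L$ loops is $2L$ and the maximal rigidity is $2L-2$, for all masses, numerators and numbers of legs. For convergent graphs in even dimension $D\ge6$ and $L\ge2$, the bound $(L-1)D/2$ holds but is never attained, by Proposition~\ref{prop chain}. We do not know whether $3L-4$ is attained for every $L\geq 2$.

\subsection{Renormalization and monodromy}
Counterterms add propagators but no loops, so renormalization preserves the bounds of Theorem~\ref{thm main}. The monodromy of a renormalized amplitude is block triangular with at most $2\lfloor DL/2\rfloor+1$ semisimple layers, however deep the matrix of contracted and cut graphs of \cite{KY} may be. It would be interesting to describe the corresponding reduction of these matrices combinatorially.

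\appendix
\section{Motivic set up}\label{app mot}
Here we prove Proposition~\ref{prop mot}. The existence of models is essentially due to Belkale and Brosnan \cite{BB}; see also \cite[Chapter 12]{HM}. We include the argument because we need several functions at once, and independence of the choice.

\subsection{Models}
\begin{defn}\label{def model}
A \emph{model} of an integrable semi-algebraic function $f$ on $\R^d$ consists of
\begin{itemize}
\item a smooth $\Bbbk$-variety $X$ of pure dimension $d$ and a closed subset $B$ of smaller dimension,
\item an oriented open semi-algebraic set $\sigma\subset X(\R)\setminus B$, whose closure $\bar\sigma$ in $X(\R)$ is compact and satisfies $\bar\sigma\setminus\sigma\subset B$,
\item a regular $d$-form $\omega$ on $X$.
\end{itemize}
We require an orientation-preserving semi-algebraic diffeomorphism $\phi$ from a dense open subset of $\sigma$ onto an open subset of $\R^d$, such that $\phi^*(f\,dx)=\omega$ and $f=0$ almost everywhere outside the image.
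\end{defn}
The set $\sigma$ has a fundamental class in $H_d(X,B)$. Since $\dim B<d$, the form has a functorial class in $H^d_{dR}(X,B)$. So a model gives a motivic period. Its types lie in $[0,d]^2$, because this holds for $H^d(X)$ and $H^{d-1}(B)$ \cite[III, 8.2.4]{De}. Enlarging $B$, and removing the new part from $\sigma$, gives a morphism of framed motives and so does not change the period.

\subsection{Existence}
Let $f_1,\dots,f_r$ be integrable and semi-algebraic. Outside a set of smaller dimension, $\R^d$ is a finite disjoint union of connected open semi-algebraic sets $C$ on which all $f_i$ are analytic. We treat each $C$ separately and take the disjoint union.

The Zariski closure of the graph of $(f_1,\dots,f_r)$ over $C$ has dimension $d$ and carries the rational forms $\omega_i=f_i\,dx$. By resolution of singularities it has a smooth projective birational model $\bar X$, with a strict normal crossing divisor $B$, with two properties. The divisor $B$ contains the zeros and poles of the non-zero $\omega_i$. Away from $B$, the graph is a union $\sigma$ of components of $\bar X(\R)\setminus B$.

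Near a point of $\bar\sigma$ choose coordinates adapted to $B$. Then $\sigma$ contains an orthant, and each non-zero $\omega_i$ is a unit times a Laurent monomial times $dt$. Integrability excludes negative exponents. So the poles of the $\omega_i$ miss $\bar\sigma$. Removing them gives models of all the $f_i$ with the same $(X,B,\sigma)$ and the same $\phi$.

\subsection{Independence}
Take two models $(X_i,B_i,\sigma_i,\omega_i)$ of $f$. Components of $X_i$ on which $\omega_i=0$ contribute nothing and can be dropped. The images of $\phi_1$ and $\phi_2$ then agree with $\{f\ne0\}$ up to sets of smaller dimension.

Let $\Sigma\subset X_1(\R)\times X_2(\R)$ be the graph of $\phi_2^{-1}\phi_1$, and let $Z$ be a resolution of its Zariski closure. Choose a closed set $B_Z\subset Z$ of smaller dimension which contains the exceptional locus and the preimage of $\bar\Sigma\setminus\Sigma$. Since the resolution is proper, $\Sigma\setminus B_Z$ is a relatively compact open subset of $Z(\R)$ with boundary in $B_Z$. The pull-backs of $\omega_1$ and $\omega_2$ agree on it, and hence on $Z$.

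Enlarge $B_i$ so that it contains the image of $B_Z$. The projections $(Z,B_Z)\to(X_i,B_i)$ send the fundamental class of $\Sigma$ to that of $\sigma_i$, because they have degree one over a dense open subset of $\sigma_i$. So both framed motives map to the same framed motive $H^d(Z,B_Z)$, and the two periods agree.

This defines $\int^\mm f$ and proves part (1) of Proposition~\ref{prop mot}. Functions related by a change of variables have the same models, and linearity follows from the existence of a common model. This is part (2). A product of models is a model of the product, so part (3) is the K\"unneth formula. \qed

\section{A volume estimate}\label{app vol}
Here we prove Proposition~\ref{prop vol}. Let $\OO\subset\KK$ be the ring of integers, with $\vol\OO=1$, and let $r$ be the size of the residue field. We use the maximum norm on vectors. Let $\chi$ be an additive character which is trivial on $\OO$ and on no larger fractional ideal.

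\subsection{Passage to position space}
The residue characteristic is odd, so the sum of four squares is split over $\OO$. We may therefore write $k_e=(u_e,v_e)\in\KK^2\times\KK^2$ and $z_e=u_e\cdot v_e$. Let $\Lambda$ be the set of $u=(u_e)$ with integral net flow at every vertex. For $R$ a positive power of $r$, put $\Lambda_R=\{u\in\Lambda:|u|\le R\}$. We must bound
\[
J_R=\int_{\Lambda_R\times\Lambda_R}\prod_e\max(1,|u_e\cdot v_e|)^{-1}\,du\,dv
\]
independently of $R$. For $z\in\KK$ we have
\[
\max(1,|z|)^{-1}\le\sum_{j\ge0}r^{-j}\,1_{|z|\le r^j}=\int_\OO(1-\log_r|x|)\,\chi(xz)\,dx .
\]
Hence
\[
J_R\le\int_{\OO^N}\prod_e(1-\log_r|x_e|)\,G_R(x)\,dx,\qquad G_R(x)=\int_{\Lambda_R\times\Lambda_R}\chi\Big(\sum_ex_e\,u_e\cdot v_e\Big)du\,dv .
\]
For a bilinear form $\beta$ and lattices $M_1,M_2$, the integral of $\chi(\beta)$ over $M_1\times M_2$ equals
\[
\vol(M_2)\,\vol\{u\in M_1:\beta(u,M_2)\subset\OO\}.
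\]
It increases with $M_1$, and by symmetry with $M_2$. So $G_R(x)$ increases with $R$. We compute its limit when all $x_e\neq0$.

Let $\mathcal A$ be the set of $a=(a_1,\dots,a_V)\in(\OO^2)^V$ with $a_2=0$. For an edge $e$ from $i$ to $j$ put $a_e=a_j-a_i$. The indicator function of $\Lambda$ is $\int_{\mathcal A}\chi(\sum_e a_e\cdot u_e)\,da$. For $\alpha,\beta\in\OO^2$, $x\in\OO$ and $R\ge1/|x|$, integrating first over $v$ gives
\[
\int_{|u|,|v|\le R}\chi(x\,u\cdot v+\alpha\cdot u+\beta\cdot v)\,d^2u\,d^2v=|x|^{-2}\chi(-\alpha\cdot\beta/x).
\]
Let $\mathsf R(a)$ be the $N\times(N+2)$ matrix of the linear map $b\mapsto(a_e\cdot b_e)_e$ on $\mathcal A$. It is the rigidity matrix of the planar bar framework with joints $a_i$. With $y_e=1/x_e$, we find for large $R$
\[
G_R(x)=\prod_e|x_e|^{-2}\int_{\mathcal A^2}\chi\big(-y\cdot\mathsf R(a)b\big)\,da\,db=\prod_e|x_e|^{-2}\,\vol\{a\in\mathcal A:\mathsf R(a)^Ty\text{ is integral}\}.
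\]
Let $\mu(a)\le1$ be the largest absolute value of an $N\times N$ minor of $\mathsf R(a)$. We will see that $\mu>0$ almost everywhere. By the Smith normal form, the set of $y$ with $\mathsf R(a)^Ty$ integral has volume $1/\mu(a)$ and lies in the ball of radius $1/\mu(a)$. Since $dy=\prod|x_e|^{-2}dx$, we obtain
\[
J_R\le\int_{\mathcal A}\frac{(1-\log_r\mu(a))^N}{\mu(a)}\,da .
\]
It remains to show that $\mu^{-1-\theta}$ is integrable for some $\theta>0$.

\subsection{Two minors}
Write $[\alpha,\beta]$ for the determinant of two vectors, and $\langle i,j,l\rangle=|[a_j-a_i,a_l-a_i]|\le1$. Put
\[
A_i=\langle i-3,i-1,i\rangle,\qquad B_i=\langle i-3,i-2,i\rangle,\qquad C_i=\langle i-2,i-1,i\rangle .
\]
The graph is built from the path $1,2,3$ by joining each new vertex $i$ to $i-1$ and $i-3$. Keep one coordinate of $b_1$, one of $b_3$, and both coordinates of each $b_i$ with $i\ge4$. The resulting minor is block triangular, and the best choice of the two coordinates gives
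\[
\mu\ge|a_1|\,|a_3|\prod_{i=4}^VA_i .
\]
The number $\mu$ does not depend on which vertex is held fixed. The symmetry $i\mapsto V+1-i$ of the graph therefore gives
\[
\mu\ge|a_V-a_{V-1}|\,|a_{V-2}-a_{V-1}|\prod_{i=4}^VB_i\ge C_V\prod_{i=4}^VB_i .
\]
Put $w_i(\eta)=|a_i-a_{i-2}|^{-1}C_i^{-\eta}$. For $0<\theta<1$, write $\mu^{-1-\theta}=\mu^{-1+\theta}\mu^{-2\theta}$ and use one bound for each factor:
\begin{equation}\label{eq mu}
\mu^{-1-\theta}\le|a_1|^{-1}|a_3|^{-1}\,w_V(2\theta)\prod_{i=4}^VA_i^{-1+\theta}B_i^{-2\theta}.
\end{equation}

\subsection{Removing one vertex}
\begin{lem}\label{lem step}
For $0<2\theta\le\eta<1/3$ there is a constant $c$ such that, for $i\ge4$,
\[
\int_{\OO^2}A_i^{-1+\theta}B_i^{-2\theta}\,w_i(\eta)\,da_i\le c\,w_{i-1}(6\eta).
\]
\end{lem}
\begin{proof}
Let $\alpha,\beta,\xi$ be the positions of $a_{i-3},a_{i-1},a_i$ relative to $a_{i-2}$. We may assume that $\delta=|[\alpha,\beta]|=C_{i-1}$ is non-zero. Write $\xi=\lambda\alpha+t(\beta-\alpha)$. Then
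\[
d\xi=\delta\,d\lambda\,dt,\qquad A_i=\delta|\lambda-1|,\qquad B_i=\delta|t|,\qquad C_i=\delta|t-\lambda| ,
\]
and in particular $|t|\le1/\delta$.

Looking at the larger coordinate of $\beta-\alpha$ gives $|\xi|\ge|\beta-\alpha|\,|t-t_0|$ for some $t_0$ independent of $t$. Also $|\xi|\ge|[\xi,\beta-\alpha]|=\delta|\lambda|$. Hence
\[
|\xi|\ge|\beta-\alpha|\,|t-t_0|^{1-3\eta}(\delta|\lambda|)^{3\eta}.
\]
Since $B_i^{-2\theta}\le B_i^{-\eta}$, the integral is at most
\[
\frac{\delta^{\theta-5\eta}}{|\beta-\alpha|}\int_\KK\frac{d\lambda}{|\lambda-1|^{1-\theta}|\lambda|^{3\eta}}\int_{|t|\le1/\delta}\frac{dt}{|t-t_0|^{1-3\eta}\,|t|^\eta\,|t-\lambda|^\eta}.
\]
The inner integrand is bounded by the sum of $|t-t'|^{-1+\eta}$ over $t'\in\{t_0,0,\lambda\}$. So the inner integral is $O(\delta^{-\eta})$, uniformly in $\lambda$ and $t_0$. The outer integral converges because $0<\theta<3\eta<1$. The total is $O(|\beta-\alpha|^{-1}\delta^{-6\eta})$, as claimed.
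\end{proof}

Choose $\theta>0$ with $\eta=2\cdot6^L\theta<1/3$. Integrate \eqref{eq mu} over $a_V,\dots,a_4$ in turn, using Lemma~\ref{lem step} each time. Up to a constant, what remains is
\[
\int_{\OO^2\times\OO^2}\frac{da_1\,da_3}{|a_1|\,|a_3|\,|a_1-a_3|\,|[a_1,a_3]|^\eta}.
\]
This is symmetric in the three points $a_1,a_2,a_3$, and the two longest sides of an ultrametric triangle are equal. So we may restrict to $|a_1|\le|a_3|=|a_1-a_3|$. The integral over $a_1$ is then $O(|a_3|^{-1-2\eta})$, which is integrable over $\OO^2$. This proves Proposition~\ref{prop vol}. \qed

\end{document}
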